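\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{conj*}{Conjecture}
\numberwithin{equation}{section}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbK}{\mathbb{K}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\frakg}{\mathfrak{g}}
\newcommand{\frakh}{\mathfrak{h}}
\newcommand{\frakl}{\mathfrak{l}}
\newcommand{\frakso}{\mathfrak{so}}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Span}{span}

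\title[Geodesic submanifolds in variable negative curvature]{Pinching, measure rigidity, and totally geodesic submanifolds of negatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Filip, Fisher, and Lowe conjectured that a closed negatively curved manifold with infinitely many maximal closed totally geodesic submanifolds of dimension at least two is locally symmetric.
We prove this in every codimension for smooth, strictly quarter-pinched metrics, and we show that it is false in general, even for real-analytic metrics.
The positive result comes from a Ratner-type classification of invariant measures in variable curvature.
\end{abstract}

\maketitle

\section{Introduction}

A finite-volume real or complex hyperbolic manifold can contain infinitely many maximal totally geodesic submanifolds of dimension at least two only if it is arithmetic.
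This is due to Bader, Fisher, Miller, and Stover \cite{BFMS,BFMS2}, with independent work of Margulis--Mohammadi \cite{MM} on closed $3$-manifolds and of Baldi--Ullmo \cite{BU} on complex submanifolds.
Miller \cite{Mil} has recently found an analogue for convex cocompact hyperbolic manifolds with Fuchsian ends.
In all of these results the metric is locally symmetric to begin with, and one would like to know whether the submanifolds already force this.

For hypersurfaces and real-analytic metrics they do.
Filip, Fisher, and Lowe \cite{FFL} proved that a closed analytic negatively curved manifold of dimension at least three with infinitely many closed totally geodesic hypersurfaces has constant curvature.
Earlier results on hypersurfaces are due to Zeghib \cite{Zeg} and Lowe \cite{Low}.
Variants for magnetic flows and for products appear in \cite{MT,Han}, and Zhang \cite{Zha} has answered a related question about general Anosov flows in the negative.
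In arbitrary codimension, the expected statement is the following (see \cite{FFL} and \cite[Conj~6.9]{Fil}).

\begin{conj*}[Filip--Fisher--Lowe]
A closed Riemannian manifold of negative sectional curvature with infinitely many maximal closed totally geodesic submanifolds of dimension at least two is locally symmetric.
\end{conj*}

Submanifolds are connected and may be immersed.
A proper closed totally geodesic submanifold is \emph{maximal} if it lies in no other one of larger dimension.
We show that the truth of the conjecture depends on the pinching of the curvature.

\begin{thm}\label{thm:pinched}
Let $M$ be a closed smooth Riemannian manifold with sectional curvatures in $(-4,-1]$.
If $M$ contains infinitely many maximal closed totally geodesic submanifolds of dimension at least two, then $M$ has constant curvature and is arithmetic.
\end{thm}

Without the pinching hypothesis, the conjecture is false.

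\begin{thm}\label{thm:counter}
For every even $n\ge10$, there is a closed real-analytic Riemannian $n$-manifold of negative sectional curvature which is not locally symmetric and contains infinitely many pairwise disjoint, embedded, maximal closed totally geodesic surfaces.
For every $n\ge20$ divisible by four, there is such an example with $4$-dimensional submanifolds in place of surfaces.
Each example also contains a complete totally geodesic submanifold whose closure is a submanifold that is not totally geodesic.
\end{thm}

The proof of Theorem~\ref{thm:pinched} adapts the strategy by which Miller \cite[\S3--4]{Mil} identifies a limit of volume measures in an infinite-volume hyperbolic manifold.
It has three steps.
\begin{enumerate}
\item Form a limiting measure and show, by a blow-up, that it gives no mass to any proper closed totally geodesic submanifold.
\item Determine a carrier of least dimension for each of its ergodic components.
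\item Show that each component is the volume measure of a closed totally geodesic submanifold.
\end{enumerate}

The last two steps give a measure classification.
Let $\calF_k(M)$ be the bundle of orthonormal $k$-frames.
A \emph{$k$-measure} is a probability measure on $\calF_k(M)$ which is invariant under the frame flow and $\SO(k)$ and is carried by the frames tangent to complete totally geodesic $k$-dimensional submanifolds.
In constant curvature these are the $\SO_0(k,1)$-invariant probabilities, which are classified by Ratner's theorem \cite{Rat}.

\begin{thm}\label{thm:measure}
Let $M$ be a closed smooth Riemannian manifold with sectional curvatures in $(-4,-1]$, and let $2\le k<\dim M$.
Every ergodic $k$-measure is the normalized volume on a component of $\calF_k(Q)$, where $Q$ is a closed totally geodesic submanifold, possibly $M$ itself.
Either $\dim Q=k$ or $Q$ has constant curvature.
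\end{thm}

A general theory of extra invariance in smooth dynamics has been developed by Brown, Eskin, Filip, and Rodriguez Hertz (see \cite{Fil}).
We do not use it.

\bigskip\noindent\textbf{Outline of the proofs.}
Section~\ref{sec:limit} carries out the first step and needs no pinching.
The blow-up is that of \cite[\S4.2]{Mil}, where the normal directions are excluded by comparing recurrence at two boundary components.
Here we compare recurrence along the different geodesics through one point.

The carriers in \cite[\S4.3]{Mil} are algebraic sets, and their symmetry comes from Ratner's theorem on the boundary.
Neither is available to us.
We instead take a smooth submanifold of least dimension with positive measure.
Minimality then allows us to differentiate identities which hold only almost everywhere.
Tangent vectors to this carrier are infinitesimal deformations of a totally geodesic submanifold, which we study in Section~\ref{sec:jacobi}.
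Pinching forces certain invariant tensors to vanish, a device going back to Kanai \cite{Kan}, and we deduce that the deformations are those found in hyperbolic space.
In Section~\ref{sec:carrier}, we conclude that the carrier is infinitesimally the frame bundle of a hyperbolic manifold.
In Section~\ref{sec:drift}, pinching keeps the nonlinear errors small enough to run Ratner's polynomial divergence argument, in the form given by Einsiedler \cite{Ein}.

This proof also indicates where to look for a counterexample.
It shows that a submanifold which can be deformed at all can be rotated about its geodesics.
A complex line in the complex hyperbolic plane cannot be rotated in this way among complex lines.
Since two distinct complex lines share no tangent vector, they can be pushed independently into extra dimensions.
In Section~\ref{sec:counter}, we build a negatively curved metric in which the resulting copy of the space of complex tangent lines is foliated by totally geodesic surfaces, although the original plane is no longer totally geodesic.
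The local model is reminiscent of the exotic $\mathrm{CAT}(-1)$ spaces of Monod and Py \cite{MP}.
Appendix~\ref{sec:analytic} makes the metric analytic.

Our examples are metrics on complex and quaternionic hyperbolic manifolds.
We do not know whether the hypothesis of the conjecture forces the fundamental group to be a lattice.

\section{Background}\label{sec:background}

Until the end of Section~\ref{sec:drift}, $M=\Gamma\backslash X$ is a closed smooth $n$-manifold with universal cover $X$ and sectional curvatures in $[-b^2,-1]$, and $2\le k<n$.
From Section~\ref{sec:jacobi} onward we also assume that $b<2$.
Our sign convention makes the Jacobi equation $J''+R(J,\dot c)\dot c=0$.

\subsection{Planes and invariant measures}

A \emph{$k$-plane} is a complete totally geodesic $k$-dimensional submanifold $P\subseteq X$.
The closed totally geodesic submanifolds of $M$ are the compact quotients $\Gamma_P\backslash P$, where $\Gamma_P$ is the stabilizer of $P$.
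Such a plane is determined by the limit set of the finitely generated group $\Gamma_P$, so there are only countably many of them.

Write $z=(x;e_1,\ldots,e_k)$ for a point of $\calF_k=\calF_k(M)$ and $\varphi_t$ for the frame flow along $e_1$.
The frames tangent to $k$-planes form a compact set $\calZ_k$.
For $z\in\calZ_k$, let $P_z$ be the corresponding plane, which is defined up to $\Gamma$.
The \emph{leaf} of $z$ is the image in $\calF_k$ of the frames of $P_z$ with the same orientation as $z$.
It is parametrized by $(\kappa,t,\kappa')\mapsto\varphi_t(z\kappa)\kappa'$ with $\kappa,\kappa'\in\SO(k)$.
Fubini's theorem therefore gives the following for every $k$-measure $\mu$.
\begin{itemize}
\item[(F)] A Borel set is $\mu$-null if and only if it meets the leaf of $\mu$-almost every point in a set of zero volume.
\end{itemize}
The same statement holds for an invariant probability of a locally free Lie group action, with orbits as leaves.

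\begin{lemma}\label{lem:small}
In either setting, suppose that the leaves have dimension $h$ and that some set of $\sigma$-finite $h$-dimensional Hausdorff measure has positive mass.
Then some leaf has positive mass.
For a $k$-measure, this leaf comes from a closed totally geodesic submanifold, and the measure on it is a multiple of volume.
\end{lemma}

\begin{proof}
Only countably many leaves can meet the given set in positive volume, and by (F) their union has positive mass.
On a single leaf, invariance makes the measure a multiple of volume.
Thus $\Gamma_P\backslash P$ has finite volume.
Its injectivity radius is bounded below, so it is compact.
\end{proof}

\subsection{Jacobi fields and recurrence}

The Jacobi fields perpendicular to a unit speed geodesic are the direct sum of the stable and unstable fields.
The stable fields are those bounded in forward time, and they satisfy
\begin{equation}\label{eqn:rates}
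|J'|\le b|J|,\qquad \langle J',J\rangle\le-|J|^2.
\end{equation}
In particular, they decay at a rate between $1$ and $b$.
Reversing time gives the unstable fields.

We use Poincar\'e recurrence for a finite invariant measure in two forms.
First, a finite Borel function tends to infinity along almost no forward or backward orbit.
Second, suppose that a linear cocycle is a sum of subbundles with uniformly separated growth rates, and call a subspace \emph{split} if it is the sum of its intersections with them.
The iterates of any subspace approach the closed set of split subspaces.
Hence every finite invariant measure on the Grassmann bundle is carried by split subspaces, and every measurable invariant subbundle is split almost everywhere.

For a plane $P$, let $V_P$ be the space of smooth normal fields along $P$ which are Jacobi fields along every geodesic of $P$.
Polarization and the Bianchi identity give
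\begin{equation}\label{eqn:prolong}
\nabla^2_{v,u}J=R(v,J)u
\end{equation}
for $J\in V_P$ and $u,v\in TP$.
Such a field is determined by its $1$-jet at one point.

These fields are the infinitesimal deformations of $P$.
Indeed, $\calZ_k$ is cut out locally by countably many smooth equations, which say that the second fundamental form of $p\mapsto\exp_x(\sum p_ie_i)$ vanishes.
Let $\calT_z\subseteq T_z\calF_k$ be the common kernel of their differentials.
A tangent vector at $z$ is the $1$-jet at $x$ of the variation field of this map.
The linearized second fundamental form is $\nabla^2_{u,u}J+R(J,u)u$, where $J$ is the normal part of the variation field.
Therefore
\begin{equation}\label{eqn:tangent}
\calT_z/T_z(\mathrm{leaf})\cong V_{P_z}.
\end{equation}
By Equation~\eqref{eqn:prolong}, the derivative of the flow takes the $1$-jet of $J$ at $z$ to its $1$-jet at $\varphi_tz$.

\section{The limiting measure and nonconcentration on closed submanifolds}\label{sec:limit}

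Given distinct maximal closed totally geodesic $k$-dimensional submanifolds $\Sigma_i$, let $\mu_i$ be the normalized volume on $\calF_k(\Sigma_i)$.
After passing to a subsequence, these converge weak-$*$ to a $k$-measure $\mu_\infty$.
If $Q\ne M$ is a closed totally geodesic submanifold, maximality gives $\mu_i(\calF_k(Q))=0$ for all but at most one $i$.
We show that this passes to the limit.

\begin{prop}\label{prop:blowup}
For every closed totally geodesic submanifold $Q\ne M$, we have $\mu_\infty(\calF_k(Q))=0$.
\end{prop}

\begin{proof}
Write $Q=\Gamma_P\backslash P$ and lift the measures to Radon measures over $\Gamma_P\backslash X$, where $Q$ is embedded.
Take the real projective blow-up of the frame bundle along the compact submanifold $\calF_k(Q)$.
The flow and the rotations lift to it, and so do the measures $\mu_i$ for large $i$.
The blow-down map is proper, so a subsequence of the lifts converges to an invariant measure projecting to the lift of $\mu_\infty$.
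If the proposition fails, this limit restricts to a nonzero finite invariant measure on the exceptional divisor.

A point of the divisor over $z$ is the class of a nonzero pair $(w,\Theta)$, where $w\in T_xQ^\perp$ and $\Theta:\Span(z)\to T_xQ^\perp$ is linear.
The flow acts on $(w,\Theta e_1)$ as on the initial data of a Jacobi field.
By recurrence, this field is almost surely stable, unstable, or zero.
In each case Equation~\eqref{eqn:rates} gives
$$|\Theta u|\le b|w|,\qquad |\langle\Theta u,w\rangle|\ge|w|^2,$$
for $u=e_1$.
By $\SO(k)$-invariance, these inequalities hold for almost every, hence every, unit vector $u\in\Span(z)$.
Since $k\ge2$, some such $u$ has $\langle\Theta u,w\rangle=0$.
Thus $w=0$ and then $\Theta=0$, a contradiction.
\end{proof}

\section{Infinitesimal deformations of a typical plane}\label{sec:jacobi}

We now assume that $b<2$.
By a theorem of Hirsch and Pugh \cite{HP}, the stable and unstable bundles of the geodesic flow are then $C^1$.
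When $P$ has constant curvature, we write $\bbR^{k,1}$ for the space of linear functions on its hyperboloid model.

\begin{prop}\label{prop:linear}
Let $\mu$ be a $k$-measure.
For $\mu$-almost every $z$, the plane $P=P_z$ either has $V_P=0$, or has constant curvature and satisfies $V_P=\bbR^{k,1}\otimes W_P$ for a space $W_P$ of parallel normal fields.
\end{prop}

\subsection{Three invariant tensors}

Fix a plane $P$ with $V=V_P\ne0$.
For $v\in T^1P$ with basepoint $x$, let $c_v$ be its geodesic and let $r_v$ denote restriction to $c_v$.
Put $V^0(v)=\ker r_v$, and let $V^s(v)$ and $V^u(v)$ be the preimages under $r_v$ of the stable and unstable fields.
Since $|J|$ is convex on $P$, the space $V^s(v)$ depends only on the forward endpoint of $c_v$.

A field in $V$ which vanishes at two points vanishes on the geodesic through them.
Its zero set is therefore totally geodesic, with tangent space $\ker\nabla J$.
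Let $S(v)\supseteq c_v$ be the common zero set of $V^0(v)$.

We regard these subspaces as families in the fixed vector space $V$ and write $\partial_\zeta$ for differentiation along $\zeta\in T(T^1P)$.
Where $V^0$ has locally constant dimension it is a smooth bundle, and we let $V^1$ be spanned by its sections and their first derivatives.
Let $\Omega\subseteq T^1P$ be the set near which
$$V^0,\quad V^1,\quad V^s,\quad V^u,\quad V^s+V^1,\quad V^u+V^1,\quad S,$$
all have constant dimension.
By semicontinuity, $\Omega$ is open and dense.
It is invariant under the flow and under $v\mapsto-v$, and the six bundles are $C^1$ on it.

\begin{lemma}\label{lem:osculate}
Let $v\in\Omega$.
For $J\in V^0(v)$, the map $\nabla J$ is parallel along $c_v$ and intertwines the operators $R(\cdot,\dot c_v)\dot c_v$ on the tangent and normal bundles.
If $\calN(v)$ is the parallel bundle spanned by the images of these maps, then $r_v(V^1(v))$ is the space of all Jacobi fields with values in $\calN(v)$.
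In particular, it is split.
\end{lemma}

\begin{proof}
Equation~\eqref{eqn:prolong} shows that $\nabla J$ is parallel.
Let $Y$ be the Jacobi field of $P$ corresponding to $\zeta\in T_vT^1P$ and extend $J$ to a section of $V^0$.
Differentiating the identity $r_v(J)=0$ gives $r_v(\partial_\zeta J)=-\nabla_YJ$.
Thus $\nabla J$ takes Jacobi fields to Jacobi fields, which is the intertwining property.
The initial data of $Y$ are arbitrary in $v^\perp$, so the remaining assertions follow.
\end{proof}

Let $E^s,E^u$ be the stable and unstable bundles of $T^1P$, and let $E^u_S(v)$ consist of the unstable vectors tangent to $T^1S(v)$.
For $v'\in T^1S(v)$ near $v$, we have $V^0(v')\supseteq V^0(v)$, and so equality holds.
Differentiation of sections therefore defines continuous flow-invariant tensors on $\Omega$,
\begin{align*}
\alpha&:T\Omega\otimes T\Omega\otimes V^0\longrightarrow V/V^1,& \alpha(\zeta,\zeta',J)&=\partial_\zeta\partial_{\zeta'}J,\\
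\beta&:E^u\otimes(V^s/V^0)\longrightarrow V/(V^s+V^1),& \beta(\zeta,J)&=\partial_\zeta J,\\
\gamma&:E^u_S\otimes(V^s/V^0)\longrightarrow V/V^s,& \gamma(\zeta,J)&=\partial_\zeta J.
\end{align*}

\begin{lemma}\label{lem:tensors}
For $\mu$-almost every $z$ with $V_{P_z}\ne0$, these tensors vanish on $\Omega$ and $r_v(V)$ is split for a dense set of $v$.
\end{lemma}

\begin{proof}
Give $V^0(v)$ the norm $|\nabla J(x)|$, which is constant along the flow.
Give the subquotients of $V/V^0(v)$ the norms induced by $(J(x),\nabla_vJ)$.
The norms of the tensors at $v=e_1$, extended by zero off $\Omega$, are then Borel functions of $z$.

A nonzero element of $V/(V^s+V^1)$ or $V/V^s$ grows at least like $e^t$ in forward time.
The sources of $\beta$ and $\gamma$ grow at most like $e^{(b-1)t}$.
If either tensor is nonzero, its norm therefore grows at least like $e^{(2-b)t}$.

The tensor $\alpha$ is symmetric in $\zeta,\zeta'$ and vanishes when one of them is the flow direction.
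On $E^s\otimes E^s\otimes V^0$, the source contracts at least like $e^{-2t}$ and the target at most like $e^{-bt}$.
The same holds on $E^u\otimes E^u\otimes V^0$ in backward time.
On $E^s\otimes E^u\otimes V^0$, the source grows at most like $e^{(b-1)|t|}$.
Since $r_v(V^1)$ is split, we have
\begin{equation}\label{eqn:intersection}
(V^s+V^1)\cap(V^u+V^1)=V^1,
\end{equation}
so a nonzero element of $V/V^1$ grows at least like $e^{|t|}$ in one time direction.
Hence a nonzero $\alpha$ also has norm tending to infinity in one time direction.

Recurrence now shows that the tensors vanish and $r_{e_1}(V)$ is split for almost every $z$.
Property (F) and continuity complete the proof.
\end{proof}

\subsection{Identification of the deformations}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
Fix $P$ as in Lemma~\ref{lem:tensors} and let $v\in\Omega$.
We first show that $V^1(v)=V$.
Since $\alpha=0$, the bundle $V^1$ is locally constant.
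Since $\beta=0$ and $V^s$ is constant along weak stable leaves, $V^s+V^1$ is locally constant too.
Its value near $v$ therefore contains $V^s(v')$ whenever the forward endpoint of $v'$ lies in a certain open set $O\subset\partial P$.
Choose $v'$ with both endpoints in $O$ and with $r_{v'}(V)$ split.
Then $V=V^s(v')+V^s(-v')$, and hence $V^s(v)+V^1(v)=V$.
The same holds for $V^u$, so $V^1(v)=V$ by Equation~\eqref{eqn:intersection}.

By Lemma~\ref{lem:osculate}, the fiber of $\calN(v)$ at $x$ is $\calN_x=\{J(x)\mid J\in V\}$ and
\begin{equation}\label{eqn:full}
\{(J(x),\nabla_vJ)\mid J\in V\}=\calN_x\oplus\calN_x.
\end{equation}
This space is nonzero.
Otherwise $V^0=V$ near $v$, and every element of $V$ would vanish on an open set.

We next show that $S(v)=c_v$.
Suppose that $S=S(v)$ has dimension at least two.
Since $\gamma=0$, the space $V^s$ is constant near $v$ in $T^1S$.
Each $J\in V^s(v)$ is thus bounded toward every point of an open subset of $\partial S$.
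It vanishes on the geodesics joining two such points, hence on an open subset of $S$, and hence on $S$.
This gives $V^s(v)=V^0(v)$, whereas $r_v(V)$ contains nonzero stable fields by Lemma~\ref{lem:osculate}.

We can now find isometries of $P$.
For $J,J'\in V$, the $1$-form
$$\omega(u)=\langle\nabla_uJ,J'\rangle-\langle J,\nabla_uJ'\rangle,$$
is constant on the velocity of each geodesic, so it is dual to a Killing field of $P$.
Take $J\in V^0(v)$ and $w\in\calN_x$, and use Equation~\eqref{eqn:full} to choose $J'$ with $J'(x)=0$ and $\nabla_vJ'=w$.
Then $\omega$ vanishes at $x$ and $(\nabla_v\omega)(u)=\langle\nabla_uJ,w\rangle$.
As $J$ and $w$ vary, the common kernel of these covectors is $T_xS(v)=\bbR v$.
The isotropy group at $x$ therefore has an open orbit on the unit sphere, and so it is transitive there.
This holds for a dense set of $x$, hence for all $x$ by the Arzel\`a--Ascoli theorem.
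Consequently $P$ is two-point homogeneous, and thus a symmetric space of rank one \cite[\S8.12]{Wolf}.
Since $b<2$, it has constant curvature $-\lambda^2$, with $\lambda\ge1$.

Lemma~\ref{lem:osculate} now gives $R(w,v)v=-\lambda^2w$ for $v\in\Omega$ and $w\in\calN_x$.
By continuity, every $J\in V$ satisfies $\nabla_t^2J=\lambda^2J$ along all unit speed geodesics.
Fix the basepoint $x_0$ of a vector in $\Omega$ and put $W=\calN_{x_0}$.
Trivialize the normal bundle by parallel transport along rays from $x_0$ and write $\nabla=d+A$.
In this trivialization
$$J(\exp_{x_0}(tu))=\cosh(\lambda t)J(x_0)+\lambda^{-1}\sinh(\lambda t)\nabla_uJ(x_0).$$
By Equation~\eqref{eqn:full}, $\nabla_uJ(x_0)\in W$ for an open set of $u$, hence for all $u$.
Thus $J$ is a $W$-valued linear function on the hyperboloid, and $\calN_x=W$ for an open dense set of $x$.

In particular, $J$ also satisfies $J''=\lambda^2J$ for the trivial connection.
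Subtracting the two equations at a zero of $J$ gives $A(v)\nabla_vJ=0$.
By Equation~\eqref{eqn:full}, $A(v)$ annihilates $W$ for a dense set of $v$, hence for all $v$.
The constant sections with values in $W$ are therefore parallel, and by density they satisfy $R(w,v)v=-\lambda^2w$ everywhere.
Their products with linear functions belong to $V$, so $V=\bbR^{k,1}\otimes W$.
\end{proof}

\section{Minimal carriers}\label{sec:carrier}

Let $\mu$ be an ergodic $k$-measure.
A \emph{carrier} is an embedded smooth submanifold $T\subseteq\calF_k$ of least dimension among those with $\mu(T)>0$.
Hypersurfaces of $T$ are null, so carriers have the following property.
\begin{itemize}
\item[(C)] The differential of a smooth function on $T$ vanishes at almost every zero of the function.
\end{itemize}
Applying (C) to local defining functions gives two consequences.
Two carriers have the same tangent space at almost every common point, and the bracket of two vector fields tangent to $T$ almost everywhere is again tangent almost everywhere.
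Moreover, a vector field whose flow preserves $\mu$ is tangent to $T$ almost everywhere.
If it were not, a set of positive measure would have infinitely many disjoint translates.

By ergodicity, countably many carriers cover almost every point.
Their tangent spaces form a measurable field $T^\mu_z$, invariant under the flow and $\SO(k)$.
It contains the tangent space of the leaf, and (C) gives $T^\mu_z\subseteq\calT_z$.
If the carriers have the dimension of a leaf, Lemma~\ref{lem:small} proves Theorem~\ref{thm:measure} with $\dim Q=k$.
We assume from now on that their dimension is larger.

By Equation~\eqref{eqn:tangent} and Proposition~\ref{prop:linear}, almost every plane has constant curvature $-\lambda^2$, where $\lambda$ is constant by ergodicity.
Read in the frame $z$, the flow acts on $\bbR^{k,1}\otimes W_{P_z}$ by a diagonal subgroup of $\SO_0(k,1)$ on the first factor and by parallel transport on the second.
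By recurrence, the image of $T^\mu_z$ is split with respect to the three weight spaces, so it is preserved by this subgroup.
By $\SO(k)$-invariance it is preserved by the conjugates of the subgroup, which generate $\SO_0(k,1)$.
It therefore equals $\bbR^{k,1}\otimes W_z$ for a subspace $W_z\perp\Span(z)$ which is $\SO(k)$-invariant and parallel along the flow.

Put $D_z=\Span(z)\oplus W_z$ and $m=\dim D_z>k$.
We have shown that $T^\mu_z$ consists of the variations $(\dot x;\dot e_1,\ldots,\dot e_k)$ of $z$ with all entries in $D_z$.
Complete $z$ by a Haar-random orthonormal basis of $W_z$ to obtain a measure $\widehat\mu$ on $\calF_m$.
It is invariant and ergodic under the group generated by the flow and $\SO(k)\times\Or(m-k)$.

Let $\frakh=\frakso(m,1)$ be the isometry algebra of hyperbolic $m$-space of curvature $-\lambda^2$.
There is a linear map $\zeta\mapsto\zeta^*$ from $\frakh$ to vector fields on $\calF_m$, sending $\frakso(m)$ to the rotation fields and the unit transvections to the horizontal fields along $e_1,\ldots,e_m$.
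By the structure equations, $[\zeta^*,\zeta'^*]=[\zeta,\zeta']^*$ at a frame $y$ provided that
\begin{equation}\label{eqn:curvature}
R(u,u')u''=-\lambda^2\bigl(\langle u',u''\rangle u-\langle u,u''\rangle u'\bigr)\qquad\text{for }u,u',u''\in\Span(y).
\end{equation}
Brackets involving a rotation field obey this rule at every frame.

\begin{prop}\label{prop:carrier}
There are countably many $\Or(m-k)$-invariant submanifolds $\widehat T\subseteq\calF_m$ of dimension $\dim\frakh$ such that $\widehat\mu$-almost every $y$ lies on one of them with $T_y\widehat T=\frakh^*(y)$.
Equation~\eqref{eqn:curvature} holds on $\supp\widehat\mu$.
\end{prop}

\begin{proof}
Let $\pi:T\to M$ be the projection from a carrier, so that $\pi_*T_zT=D_z$ almost everywhere.
After shrinking $T$ about a typical point, choose $m-k$ vector fields on $T$ whose projections are independent modulo $\Span(z)$.
Together with $e_1,\ldots,e_k$, they span a smooth bundle which agrees with $D$ almost everywhere, and which we also call $D$.
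Let $\widehat T$ consist of the completions of frames $z\in T$ to orthonormal bases of $D_z$.
It has dimension $\dim\frakh$.
Locally $\widehat T=T\times\Or(m-k)$ and $\widehat\mu$ is the product of $\mu$ with Haar measure.
By the theorems of Sard and Fubini, (C) also holds for $\widehat T$.

Define the tensor $\sigma(Z,u)=\nabla_Zu\bmod D$ for vector fields $Z$ on $T$ and sections $u$ of $D$.
For each vector field $Z'$, the section $\pi_*Z'\bmod D$ vanishes almost everywhere, and by (C) so does its derivative.
Hence $\nabla_Z\pi_*Z'\equiv\sigma(Z,\pi_*Z')$ modulo $D$ almost everywhere.
Since the connection is torsion-free, it follows that
$$\sigma(Z,\pi_*Z')=\sigma(Z',\pi_*Z),$$
at almost every point.
At such a point, $\sigma(Z,\cdot)=0$ whenever $\pi_*Z=0$.
Thus $D$ is stationary in the vertical directions of $T$, and these are the infinitesimal rotations of $z$ inside $D_z$.
All the fields in $\frakso(m)^*$ are therefore tangent to $\widehat T$ almost everywhere.
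So is the generator of the flow, which preserves $\widehat\mu$.
Brackets give the other horizontal fields, and comparing dimensions gives $T_y\widehat T=\frakh^*(y)$.

Finally, $R(e_1,e_2)e_2+\lambda^2e_1$ vanishes almost everywhere.
By repeated use of (C), so do all its iterated derivatives along rotation fields.
It is polynomial on each $\SO(m)$-orbit, so it vanishes on the entire orbit of almost every frame.
Polarization gives Equation~\eqref{eqn:curvature}, which is a closed condition.
\end{proof}

\section{Extra invariance and the proofs of Theorems~\ref{thm:measure} and \ref{thm:pinched}}\label{sec:drift}

Let $\calM$ be the set of probabilities on $\calF_m$ whose $\Or(m-k)$-average is $\widehat\mu$.
Each of them projects to $\mu$, is supported in $\supp\widehat\mu$, and gives full measure to the typical points of Proposition~\ref{prop:carrier}.
Write $\frakg_j=\frakso(j,1)\subseteq\frakh$ for the subalgebra associated to the first $j$ vectors.
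The measure $\widehat\mu$ is invariant under the flows of $\frakg_k^*$.
Choose $j\le m$ maximal such that some $\nu\in\calM$ is invariant under the flows of $\frakg_j^*$.
Our goal is to show that $j=m$.

Let $y\in\supp\nu$.
Parallel transport of $y$ along any geodesic tangent to $\Span(e_1,\ldots,e_j)$ stays in $\supp\nu$, where Equation~\eqref{eqn:curvature} holds.
Thus the Jacobi fields $J$ of this radial family stay in the span of the first $j$ transported vectors.
The variation of $e_l$ along $J$ is the integral of $R(\dot c,J)e_l$, which lies in this span for $l\le j$ and vanishes for $l>j$.
Hence $e_1,\ldots,e_j$ are tangent to a $j$-plane of curvature $-\lambda^2$, along which the other vectors extend to parallel fields.
It follows that $G=\SO_0(j,1)$ acts locally freely on $\supp\nu$ and preserves $\nu$.
We write $a_t\in G$ for the frame flow.

Fix $\Or(m)$-invariant metrics on $\calF_m$ and $\frakh$, chosen so that $\|\Ad a_t\|=e^{\lambda|t|}$.
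The following estimate is our second use of pinching.

\begin{lemma}\label{lem:shadow}
Suppose that $y,y'\in\supp\nu$ and $y'=\exp_y(\zeta^*+O(|\zeta|^2))$ with $\zeta\in\frakh$.
If $g\in G$ and $\|\Ad g\|\,|\zeta|$ is sufficiently small, then
$$y'g=\exp_{yg}\bigl((\Ad(g^{-1})\zeta)^*+O(\|\Ad g\|^2|\zeta|^2)\bigr),$$
with constants depending only on $M$ and the constant in the hypothesis.
\end{lemma}

\begin{proof}
Rotations act isometrically and transform the fields $\zeta^*$ exactly, so the Cartan decomposition reduces us to $g=a_t$ with $t\ge0$.
The bracket relations along the orbit of $y$ give $D\varphi_t\,\zeta^*=(\Ad(a_{-t})\zeta)^*$.
On all tangent vectors, the Jacobi equation gives $\|D\varphi_t\|\le Ce^{bt}$.

Write $\varphi_iy'=\exp_{\varphi_iy}\xi_i$, so that $\xi_{i+1}=D\varphi_1\xi_i+O(|\xi_i|^2)$.
Choose $C_1$ with $|D\varphi_i\zeta^*|\le C_1|\zeta|e^{\lambda i}$.
If $|\xi_l|\le2C_1|\zeta|e^{\lambda l}$ for all $l<i$, then
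$$|\xi_i-D\varphi_i\zeta^*|\le C'|\zeta|^2\Bigl(e^{bi}+\sum_{l<i}e^{b(i-l)}e^{2\lambda l}\Bigr)\le C''|\zeta|^2e^{2\lambda i},$$
because $b<2\le2\lambda$.
This closes the induction as long as $|\zeta|e^{\lambda i}$ is small.
A final step of length less than one is treated in the same way.
\end{proof}

\begin{prop}\label{prop:drift}
We have $j=m$.
\end{prop}

\begin{proof}
Suppose that $j<m$.
After averaging, we may assume that $\nu$ is invariant under $L=G\times\SO(m-j)$.
As $G$-modules,
$$\frakh=\frakl\oplus(\bbR^{j,1}\otimes\bbR^{m-j}),\qquad \frakl=\frakg_j\oplus\frakso(m-j).$$
If $0\ne X\in\frakg_j$ is nilpotent, then $\ad(X)^3=0$ on $\frakh$, and $X^2$ acts on $\bbR^{j,1}$ as a nonzero multiple of $x\mapsto\langle x,p\rangle p$ for a null vector $p$.
Choose finitely many such $X$ whose null vectors span $\bbR^{j,1}$.
For every $\zeta\notin\frakl$, one of them has $\ad(X)^2\zeta\notin\frakg_j$.

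By the Howe--Moore theorem \cite{HM}, a function in $L^2(\nu)$ fixed by one of the groups $\exp(\bbR X)$ is fixed by $G$.
The Birkhoff averages along each of these groups therefore converge almost everywhere to the $G$-ergodic component $\nu_y$.
Since $\widehat\mu$ is ergodic, almost every $\nu_y$ belongs to $\calM$.
By the theorems of Egorov and Lusin, we may choose a compact set $K\subseteq\widehat T\cap\supp\nu$ of positive measure with the following properties.
On $K$, we have $T_y\widehat T=\frakh^*(y)$, the map $y\mapsto\nu_y$ is continuous with values among the $G$-invariant members of $\calM$, and the Birkhoff averages of each continuous function converge uniformly.

We claim that at some $y\in K$ there is a limit of secant directions of $K$ outside $\frakl^*(y)$.
Otherwise $K$ is locally a Lipschitz graph over a space of dimension $\dim L$, and Lemma~\ref{lem:small} gives an $L$-orbit of positive measure.
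Its projection to $\calF_k$ consists of frames in a single $j$-plane and has positive $\mu$-measure.
As $j<m$, this contradicts the minimality of the carriers.
Hence there are $y_i,y_i'\in K$ converging to $y$ with
$$y_i'=\exp_{y_i}\bigl(\epsilon_i\zeta_i^*+O(\epsilon_i^2)\bigr),\qquad 0<\epsilon_i\to0,\qquad \zeta_i\to\zeta\notin\frakl.$$
Choose $X$ with $\zeta'=\ad(X)^2\zeta\notin\frakg_j$ and put $u_s=\exp(sX)$.

Fix a small $\delta>0$ and let $s=\theta(\delta/\epsilon_i)^{1/2}$ with $0\le\theta\le1$.
For large $i$ we have $\epsilon_i\|\Ad u_s\|=O(\delta)$, and
$$\epsilon_i\Ad(u_{-s})\zeta_i=\tfrac12\delta\theta^2\zeta'+o(1),$$
uniformly in $\theta$ as $i\to\infty$.
For a smooth function $f$, Lemma~\ref{lem:shadow} gives
$$f(y_i'u_s)-f(y_iu_s)=\tfrac12\delta\theta^2(\zeta'^*f)(y_iu_s)+O(\delta^2)+o(1).$$
Integrate over $\theta$ and let $i\to\infty$.
Both averages on the left converge to $\nu_y(f)$.
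Integration by parts handles the weight $\theta^2$ on the right, and we obtain
$$0=\tfrac16\delta\,\nu_y(\zeta'^*f)+O(\delta^2).$$
Letting $\delta\to0$ gives $\nu_y(\zeta'^*f)=0$ for every $f$, so the flow of $\zeta'^*$ preserves $\nu_y$.

The elements of $\frakh$ whose fields preserve $\nu_y$ form a subalgebra, since the bracket relations hold on its support.
This subalgebra contains $\frakg_j$ and a nonzero element of $\bbR^{j,1}\otimes\bbR^{m-j}$.
It therefore contains $\bbR^{j,1}\otimes w$ for some $w\ne0$, and hence an $\Or(m-j)$-conjugate of $\frakg_{j+1}$.
A translate of $\nu_y$ contradicts the maximality of $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:measure}]
The case in which the carriers have the dimension of a leaf was settled in Section~\ref{sec:carrier}.
Otherwise, Proposition~\ref{prop:drift} gives an $m$-measure $\nu\in\calM$ carried by planes of constant curvature.
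It gives positive mass to some $\widehat T$, which has the dimension of a leaf of $\calZ_m$.
By Lemma~\ref{lem:small}, it dominates a multiple of the volume on the leaf of a closed totally geodesic $m$-dimensional submanifold $Q$ of constant curvature.
Thus $\mu$ dominates a multiple of the normalized volume on $\calF_k(Q)$.
The latter is a $k$-measure, so it equals $\mu$ by ergodicity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pinched}]
By compactness, the curvatures lie in $[-b^2,-1]$ for some $b<2$.
Choose infinitely many maximal submanifolds of one dimension $k$ and form $\mu_\infty$.
There are countably many closed totally geodesic submanifolds $Q\ne M$, and each $\calF_k(Q)$ is null by Proposition~\ref{prop:blowup}.
Almost every ergodic component of $\mu_\infty$ therefore has $Q=M$ in Theorem~\ref{thm:measure}.
Since $n>k$, the manifold $M$ has constant curvature.
It is arithmetic by the theorem of Bader, Fisher, Miller, and Stover \cite[Thm~1.1]{BFMS} recalled in the introduction.
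\end{proof}

\section{Counterexamples to the conjecture without pinching}\label{sec:counter}

Let $\bbK$ be the complex numbers or the quaternions and put $d=\dim_\bbR\bbK$.
Let $(N,g_N)$ be a closed manifold locally isometric to the hyperbolic plane $\bbK H^2$.
The $\bbK$-lines in $TN$ form an $S^d$-bundle $\pi:E\to N$ of dimension $3d$.
Each is tangent to a totally geodesic copy of $\bbK H^1$, and the tangent lifts of these copies foliate $E$.
We write $F$ for the tangent bundle of this foliation and give the leaves the metric $\pi^*g_N$.

Let $B$ be the bundle of traceless symmetric forms on $TN$ which are invariant under the unit scalars of $\bbK$.
It has rank $d+1$, and carries the trace inner product and the Levi-Civita connection.
If $p_\ell$ is the orthogonal projection onto a line $\ell$, put
$$s(\ell)=\tfrac1d\bigl(p_\ell-\tfrac12\mathrm{Id}\bigr).$$
This embeds $E$ in $B$ as a sphere bundle of constant radius, and $s$ is parallel along the leaves.
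The property we need is that
\begin{equation}\label{eqn:hermitian}
w(v,v)=\langle w,s(\ell)\rangle,
\end{equation}
for every $w\in B$ and every unit vector $v\in\ell$.

\begin{prop}\label{prop:construction}
Suppose that $N$ is an embedded totally geodesic submanifold of a closed negatively curved $n$-manifold $(M,g_0)$ and that $B$ embeds in its normal bundle.
Then there are a real-analytic negatively curved metric on $M$, which is not locally symmetric, and an embedding $\iota:E\to M$ taking every leaf to a totally geodesic submanifold.
No totally geodesic submanifold of dimension strictly between $d$ and $n$ contains an open piece of a leaf.
\end{prop}

\subsection{Changing the normal geometry}

Identify a neighborhood of $N$ with a disk bundle in its normal bundle $\nu$, and write $w$ for the fiber variable and $r=|w|$.
We may take the embedding of $B$ to be isometric.
Choose a metric connection $D$ on $\nu=B\oplus B^\perp$ which preserves the splitting and is the Levi-Civita connection on $B$.
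Let $A$ be its difference with the normal connection and put $\widehat g=g_N+|Dw|^2$.
We work in finitely many charts $(x,w)$ given by orthonormal trivializations of $\nu$.
Since $N$ is totally geodesic,
$$\widehat g-g_0=2\langle A(dx)w,dw\rangle+O(r^2),$$
where the error is a smooth tensor vanishing to second order on $N$.

Fix a cutoff $\psi$ supported in the disk bundle and equal to one near $N$, and a cutoff $\chi$ equal to one on $[0,1]$ and zero on $[2,\infty)$.
For positive constants $\eta,\Lambda,\rho$, define
\begin{gather*}
f_1=\eta(\rho^2+r^2)^{1/2},\qquad f_2=\Lambda\rho^{1/2}(\rho^2+r^2)^{1/4},\\
g_1=g_0+\chi(r/\rho)(\widehat g-g_0)+\psi\,\bigl(f_1g_N+f_2|Dw|^2\bigr).
\end{gather*}
The second term changes the normal connection.
The third supplies enough negative curvature to pay for this change.

\begin{lemma}\label{lem:negative}
For $\eta$ small, then $\Lambda$ large, and then $\rho$ small, $g_1$ has negative sectional curvature.
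Along $N$, the planes tangent to the fibers have curvature tending to $-\infty$ as $\rho\to0$.
\end{lemma}

\begin{proof}
For constant vectors $Y,Z$ in a chart, $\langle R(Y,Z)Z,Y\rangle$ equals
\begin{equation}\label{eqn:linearpart}
\partial_Y\partial_Zg(Y,Z)-\tfrac12\partial_Y\partial_Yg(Z,Z)-\tfrac12\partial_Z\partial_Zg(Y,Y),
\end{equation}
plus terms quadratic in the first derivatives of $g$.
Write $Y=(u,a)$ and $Z=(u',a')$ in the coordinates $(x,w)$, and decompose $Y\wedge Z$ into
$$\sigma_0=u\wedge u',\qquad \sigma_1=a\otimes u'-a'\otimes u,\qquad \sigma_2=a\wedge a'.$$
Let $L_1,L_2,L_3$ be the contributions to Equation~\eqref{eqn:linearpart} of the second $w$-derivatives of $f_1g_N$, $f_2|dw|^2$, and $2\chi(r/\rho)\langle A(dx)w,dw\rangle$, respectively.
Then
$$L_1=-\tfrac12(\operatorname{Hess}f_1\otimes g_N)(\sigma_1,\sigma_1),\qquad L_2=-\tfrac12\operatorname{tr}\bigl(\operatorname{Hess}f_2|_{\Span(a,a')}\bigr)|\sigma_2|^2.$$
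The Hessian of a radial function has eigenvalues $f''$ and $f'/r$.
With $\tau=r/\rho$, a direct calculation gives
$$L_1\le-\frac{\eta}{2\rho}(1+\tau^2)^{-3/2}|\sigma_1|^2,\qquad L_2\le-\frac{\Lambda}{8\rho}(1+\tau^2)^{-3/4}|\sigma_2|^2.$$
The term $L_3$ involves only curvature components with one $x$-index and three $w$-indices.
Hence $|L_3|\le C\rho^{-1}|\sigma_1||\sigma_2|$ with $C$ independent of $\eta,\Lambda,\rho$, and $L_3=0$ for $\tau\ge2$.
Given $\eta$, choose $\Lambda$ so large that $|L_3|\le-\frac12(L_1+L_2)$ for $\tau\le2$.
Then choose $\tau_0\ge2$ with $\Lambda\tau_0^{-1/2}\le\eta$.

Suppose first that $\tau\ge\tau_0$.
There
$$|f_i|+|\partial f_i|+r|\partial^2f_i|\le C\eta,$$
for $i=1,2$, with $C$ independent of the parameters.
The coefficients of $|Dw|^2-|dw|^2$ are $O(r)$.
It follows that $g_1-g_0$ is $O(\eta)$ in $C^1$ and that the two curvature forms differ by $\psi(L_1+L_2)+O(\eta)|Y\wedge Z|^2$.
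Since $L_1,L_2\le0$, the curvature is negative in this region once $\eta$ is small.

Now fix $\eta,\Lambda,\tau_0$, suppose that $\tau\le\tau_0$, and let $\rho\to0$.
Here $\psi=1$ and $g_1-g_0\to0$ uniformly.
The first derivatives of $g_1$ are bounded, and so are all its second derivatives except those accounted for in $L_1,L_2,L_3$.
Thus the curvature form is $L_1+L_2+L_3+\mathcal Q$, where $\mathcal Q$ is a quadratic form in $Y\wedge Z$ with bounded coefficients.

The value $\mathcal Q(\sigma_0)$ is the curvature form of $g_1$ on a plane tangent to a slice $\{w=\mathrm{const}\}$.
The induced metric on this slice converges to $g_N$ in $C^2$, and its second fundamental form is $-\frac12\nabla f_1\otimes g_N+O(\rho)$.
The Gauss equation therefore gives $\mathcal Q(\sigma_0)\le-c|\sigma_0|^2$ with $c>0$ independent of $\rho$.
Writing $\sigma'=(\sigma_1,\sigma_2)$, the full curvature form is at most
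$$-c|\sigma_0|^2+C\bigl(|\sigma_0||\sigma'|+|\sigma'|^2\bigr)-c'\rho^{-1}|\sigma'|^2,$$
with $c'>0$ and $C$ independent of $\rho$.
This is negative for small $\rho$, and it also gives the last assertion.
\end{proof}

\subsection{Separating the lines}

Fix $g_1$ as in Lemma~\ref{lem:negative}.
Regard the $B$-component $w_B$ of $w$ as a symmetric form on $TN$.
For a small $t_0>0$, put
$$\iota(\ell)=t_0s(\ell),\qquad \epsilon=\eta t_0\bigl(\rho^2+t_0^2|s|^2\bigr)^{-1/2},\qquad g_2=g_1-\epsilon\psi\,w_B.$$
As $t_0\to0$, the metric $g_2$ converges smoothly to $g_1$, so it is negatively curved for small $t_0$.

Given an embedding $\iota$ and a constant $\kappa>0$, call a metric $g$ \emph{adapted} if
\begin{itemize}
\item[(A1)] $g(\iota_*u,\iota_*\xi)=\kappa\,g_N(\pi_*u,\pi_*\xi)$ for all $u\in F$ and $\xi\in TE$, and
\item[(A2)] $\iota$ takes the geodesics of the leaves to geodesics of $g$.
\end{itemize}
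The leaves are totally geodesic for every adapted metric.

\begin{lemma}\label{lem:adapted}
For small $t_0$, the metric $g_2$ is adapted, with $\kappa$ close to one.
\end{lemma}

\begin{proof}
For $r\le\rho$, we have
$$g_2=h_w+(1+f_2)|Dw|^2,\qquad h_w=(1+f_1)g_N-\epsilon w_B.$$
The image of a unit speed leaf geodesic is a curve $(x(t),w(t))$, where $x$ is a geodesic of $N$ tangent to the parallel line $\ell(t)$ and $w=t_0s(\ell)$ is $D$-parallel.
We compute the first variation of its energy, writing $\delta w$ for the covariant variation of $w$.
The term $(1+f_2)|Dw|^2$ contributes nothing, because $Dw/dt=0$.
By Equation~\eqref{eqn:hermitian}, the variation of $h_w(\dot x,\dot x)$ is
$$2h_w(\nabla_t\delta x,\dot x)+\langle\nabla f_1(w)-\epsilon s(\ell),\delta w\rangle.$$
The first term integrates to zero, since $h_w(\cdot,\dot x)$ is parallel.
The second vanishes by our choice of $\epsilon$.
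This proves (A2).

For (A1), note that $Dw$ vanishes on $\iota_*F$ and that $s(\ell)$ acts on $\ell$ by the scalar $1/(2d)$.
We may therefore take $\kappa=1+f_1(t_0s)-\epsilon t_0/(2d)$.
\end{proof}

\subsection{Maximality}

Let $c$ be the image of the leaf geodesic with initial velocity $u\in F$.
For a symmetric tensor $g$, the Euler--Lagrange covector
$$\calE(g)(u)_\alpha=\frac{d}{dt}\Big|_{t=0}g(\dot c,\partial_\alpha)-\frac12(\partial_\alpha g)(\dot c,\dot c),$$
is quadratic in $u$ and linear in the $1$-jet of $g$.
Condition (A2) says that $\calE(g)=0$.

Near a point $p\in\iota(E)$, choose coordinates $(x,y)\in\bbR^d\times\bbR^{n-d}$ on $M$ in which $y$ is constant on the plaques of the foliation.
Any compactly supported tensor
\begin{equation}\label{eqn:perturbation}
h=\sum q_{\alpha\beta}(x,y)\,dy^\alpha dy^\beta,
\end{equation}
satisfies $h(\iota_*F,\cdot)=0$ and $\calE(h)=0$.
Adding small sums of such tensors therefore preserves adaptedness.

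For an adapted metric, the operators $R(\cdot,u)u$ with $u\in F_p$ preserve $F_p^\perp$.
Call the metric \emph{irreducible} if, for every $p\in\iota(E)$, they have no common invariant subspace in $F_p^\perp$ other than $0$ and $F_p^\perp$.
This is a $C^2$-open condition among adapted metrics.
It implies the last assertion of Proposition~\ref{prop:construction}, since the tangent space of a totally geodesic submanifold is invariant under curvature.

\begin{lemma}\label{lem:irreducible}
There are irreducible adapted metrics arbitrarily $C^\infty$-close to $g_2$.
\end{lemma}

\begin{proof}
Take $q$ in Equation~\eqref{eqn:perturbation} to be a quadratic form in $x-x(p)$ near $p$.
By Equation~\eqref{eqn:linearpart}, adding $h$ changes $\langle R(Y,u)u,Y\rangle$ at $p$ by $-\frac12(\partial_u^2q)(dy(Y),dy(Y))$.
These variations span all of $S^2F_p^*\otimes S^2(F_p^\perp)^*$.
By compactness, there is a finite-dimensional space $\mathcal H$ of sums of such tensors for which the map from $h\in\mathcal H$ to the curvature operators at $p$ is a submersion, for every $p$ and all small $h$.

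The operators form a tuple of $\dim S^2F_p^*\ge3$ symmetric matrices of size $e=n-d$.
The tuples with a common invariant subspace of dimension $0<l<e$ form a semialgebraic set of codimension at least
$$3l(e-l)-l(e-l)\ge2(e-1).$$
Since $B$ embeds in $\nu$, we have $n\ge3d+1$, and so $2(e-1)\ge4d>\dim E$.
The set of bad pairs $(h,p)$ with $h$ small therefore projects to a null set in $\mathcal H$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:construction}]
Apply Lemmas~\ref{lem:negative}, \ref{lem:adapted}, and \ref{lem:irreducible}, and then Lemma~\ref{lem:analytic} below.
This gives an analytic, negatively curved, irreducible adapted metric.
The curvature of the leaves is close to that of the lines of $N$.
If $\rho$ was chosen small enough, some other planes have curvature more than four times as negative.
This cannot happen in a negatively curved locally symmetric space.
\end{proof}

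\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Let $q\ge5$ and $n=dq$.
Let $\mathcal O$ be $\bbZ[\sqrt2][i]$ in the complex case and $\bbZ[\sqrt2][i,j]$ in the quaternionic case.
The Hermitian form
$$-\sqrt2\,|z_0|^2+|z_1|^2+\cdots+|z_q|^2,$$
has definite Galois conjugate, so its unitary group over $\mathcal O$ acts properly and cocompactly on $\bbK H^q$ \cite{BHC}.
For $l\ge2$, the principal congruence subgroup $\Gamma_l$ of level $2^l$ is torsion-free.
Put $M_l=\Gamma_l\backslash\bbK H^q$.
The involution changing the signs of $z_3,\ldots,z_q$ descends to $M_l$.
The image $N_l$ of $\bbK H^2$ is a component of its fixed set, so it is closed, embedded, and totally geodesic.

We next embed $B$ in the normal bundle, which has rank $d(q-2)$.
This asks for a section of a bundle over the $2d$-manifold $N_l$ whose fiber is the Stiefel manifold of $(d+1)$-frames in $\bbR^{d(q-2)}$.
For $q\ge6$, the fiber is $(2d-1)$-connected and there is no obstruction.
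For $q=5$, it is $(2d-2)$-connected with $\pi_{2d-1}=\bbZ/2$ \cite[\S25.6]{Ste}, so the only obstruction lies in $H^{2d}(N_l;\bbZ/2)$.
The groups $\Gamma_2/\Gamma_l$ are $2$-groups and $\bigcap_l\Gamma_l$ is trivial.
Hence $N_l\to N_2$ has even degree for large $l$, and the obstruction vanishes on pullback.

Apply Proposition~\ref{prop:construction} to $N_l\subset M_l$.
The lines of $\bbK H^2$ orthogonal to positive vectors with coordinates in $\mathcal O$ are dense among all lines and have cocompact stabilizers.
Thus $E$ has infinitely many compact leaves.
Their images are pairwise disjoint, embedded, totally geodesic, and maximal.

Finally, Moore's ergodicity theorem shows that almost every leaf is dense in $E$.
The closure of its image is $\iota(E)$.
This submanifold has $\pi_d(E)\cong\bbZ$, so it is not aspherical and cannot be totally geodesic.
\end{proof}

\appendix

\section{Real-analytic approximation of adapted metrics}\label{sec:analytic}

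Give $M$ a real-analytic structure.
The manifold $E$, its foliation, and the geodesic flow of its leaves are analytic because $N$ is locally symmetric.
We use the standard consequences of Grauert's embedding theorem \cite{Gra}, namely that analytic maps and sections are $C^\infty$-dense and that Cartan's Theorems A and B hold for coherent analytic sheaves on $M$ \cite{Car}.

\begin{lemma}\label{lem:analytic}
Let $g$ be a smooth metric adapted to $\iota$.
After moving $g$ and $\iota$ by a diffeomorphism close to the identity, $g$ is a $C^\infty$-limit of analytic adapted metrics.
\end{lemma}

\begin{proof}
Approximating $\iota$ by an analytic embedding and extending the isotopy, we may assume that $\iota$ is analytic.
Identify $E$ with its image.
Fix an analytic tubular neighborhood, with retraction $\varpi$ and fiber variable $y$, and an analytic projection $\mathrm{pr}_F:TE\to F$.
Let $g'$ be an analytic tensor close to $g$.

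The failure of (A1) for $g'$ is a small analytic form on $F\times TE$, symmetric on $F\times F$.
Extend it to a symmetric form on $TE$ which vanishes on $\ker\mathrm{pr}_F\times\ker\mathrm{pr}_F$, and subtract its pullback by $\varpi$ from $g'$.
Now (A1) holds.
In a foliation chart of $E$, the tensor $\iota^*g'-\kappa\pi^*g_N$ then has the form in Equation~\eqref{eqn:perturbation}.
Since leaf geodesics project to geodesics of $N$, it follows that $\calE(g')$ annihilates $TE$.
Thus $e=\calE(g')$ is a small analytic symmetric form on $F$ with values in the conormal bundle.
The tensor
$$h=2\bigl\langle e(\mathrm{pr}_F\varpi_*\,\cdot\,,\mathrm{pr}_F\varpi_*\,\cdot\,),y\bigr\rangle,$$
vanishes along $E$ and satisfies $\calE(h)=-e$.
Adding it and patching with $g$ by a fixed cutoff gives an adapted metric $g''$ which is close to $g$ and analytic near $E$.

Let $\mathcal V$ be the sheaf of analytic symmetric $2$-tensors on $M$ and let $\mathcal I$ be the ideal sheaf of $E$.
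By Theorem B, some global analytic tensor $g^\flat$ has the same image as $g''$ in $\mathcal V/\mathcal I^2\mathcal V$.
By Theorem A and compactness, finitely many global sections $\sigma_i$ generate $\mathcal I^2\mathcal V$ at every point.
A partition of unity then gives $g''=g^\flat+\sum\phi_i\sigma_i$ with smooth functions $\phi_i$.
Replacing the $\phi_i$ by analytic approximations does not change the $1$-jet along $E$, so the resulting analytic metrics are adapted.
\end{proof}

\end{document}
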